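\documentclass[11pt]{article}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CP}{{\bf CP}}
\newcommand{\SP}{{\bf SP}}
\newcommand{\cp}{\mathrm{cp}}
\newcommand{\nrm}[1]{\|#1\|_\infty}

\begin{document}
\title{Cutting Planes quasi-polynomially simulates Stabbing Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Stabbing Planes (\SP) refutation shows that a polytope has no integer point by repeatedly branching on disjunctions $a\cdot x\le b-1$ or $a\cdot x\ge b$. A Cutting Planes (\CP) refutation does so by repeatedly rounding valid inequalities. {\SP} simulates {\CP}, and Fleming et al.~\cite{FGI} asked whether {\CP} can efficiently simulate {\SP}. They gave a quasi-polynomial simulation for refutations whose coefficients are \emph{small}. In this paper, we remove the restriction on the coefficients: if a polytope in $[0,1]^n$ has an {\SP} refutation of size $s$, then it has a {\CP} refutation of length $s^{O(\log n)}$. The proof rests on a deduction theorem for {\CP} whose overhead is independent of the coefficients, and which also shows that {\CP} polynomially simulates split cuts. For variables of exponentially large range, we prove an exponential separation between the two systems.
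\end{abstract}

\section{Introduction}

Let $P\subseteq\RR^n$ be a polytope with no integer point. There are two standard ways of certifying this. In \emph{Cutting Planes}~\cite{Chv,CCT}, one takes an integer vector $c$ and an integer $\beta$ such that $c\cdot x>\beta-1$ on $P$, adds the inequality $c\cdot x\ge\beta$, and repeats until nothing is left. In \emph{Stabbing Planes}~\cite{BFI}, one takes an integer vector $a$ and an integer $b$, and recursively refutes both $P\cap\{a\cdot x\le b-1\}$ and $P\cap\{a\cdot x\ge b\}$. The second system models branch-and-cut algorithms for integer programming with general disjunctions, and is equivalent to the tree-like version of Kraj\'i\v{c}ek's system R(CP)~\cite{Kra,BFI}.

Every {\CP} refutation is easily turned into an {\SP} refutation of about the same size. The converse is much less clear. A branch may cut through the middle of the polytope, whereas a cutting plane only shaves a thin layer off its boundary. Whether branching gives a real advantage has been a basic question about {\SP} since the system was introduced.

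\subsection*{Prior work}

Beame et al.~\cite{BFI} gave quasi-polynomial {\SP} refutations of the Tseitin formulas, which were then believed to be hard for {\CP}. Dadush and Tiwari~\cite{DT} translated these refutations into {\CP}. Fleming et al.~\cite{FGI} then asked whether \emph{all} {\SP} refutations can be efficiently translated, and gave a partial answer. If $P\subseteq[0,1]^n$ has an {\SP} refutation of size $s$ with coefficients of magnitude at most $C$, then it has a {\CP} refutation of length $s\cdot(nC)^{O(\log s)}$.

Their argument removes the side of a branch with the smaller subtree one hyperplane $a\cdot x=\gamma$ at a time, at the cost of one copy of that subtree per hyperplane. There can be about $nC$ such hyperplanes. Coefficients can be assumed to have $\mathrm{poly}(n)$ bits~\cite{DT}, but this leaves $C$ exponential, and then the bound is no better than brute force. Gl\"aser and Pfetsch~\cite{GP} later proved lower bounds for {\SP} with unrestricted coefficients. They used interpolation by monotone real circuits, which does not produce {\CP} refutations. To our knowledge, no subexponential simulation was known for unrestricted coefficients.

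\subsection*{Our work}

Write $\cp(P)$ for the length of a shortest {\CP} refutation of $P$. Throughout, $R\ge1$ is an integer. The case $R=1$ covers CNF formulas and $0/1$ programs. We show that

\begin{theorem}\label{thm:main}
If a polytope $P\subseteq[0,R]^n$ has an {\SP} refutation of size $s$, with arbitrary integer coefficients, then $\cp(P)\le s^{O(\log (2nR))}$.
\end{theorem}

Here the size is the number of leaves, so the refutation is not even charged for writing down its coefficients. One consequence is that \emph{every} lower bound for {\CP} over $[0,1]^n$, however it is proved, transfers to {\SP} with a loss of a factor $O(\log n)$ in the exponent. Theorem~\ref{thm:main} follows from a deduction theorem: if {\CP} can refute the negation of an inequality, then it can derive the inequality at polynomial cost.

\begin{theorem}\label{thm:deduction}
There is a number $K=K(n,R)=O(n^5R\log(2nR))$ with the following property. Let $P\subseteq[0,R]^n$ be a polytope, $a\in\Z^n$ and $b\in\Z$. If $\cp(P\cap\{a\cdot x\le b-1\})\le L$, then $a\cdot x\ge b$ has a {\CP} derivation from $P$ of length at most $K(L+1)$.
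\end{theorem}

In particular, {\CP} \emph{polynomially} simulates split cuts over $[0,1]^n$ (Corollary~\ref{cor:split}).

The step that makes Theorem~\ref{thm:deduction} independent of the coefficients shares an idea with the proof by Balaji and Datta~\cite{BD} that the unary Sum of Square Roots problem is in ${\bf P/poly}$. They avoid root separation bounds by observing that a fixed linear form, however precise its coefficients, has only as many relevant \emph{scales} as it has variables. These scales are carried by small integer vectors, their \emph{lightest basis}, and the sign of the form is decided by a short approximation at the leading scale. We also split the linear form of a branch into scales, but face a different difficulty. Their argument evaluates the form only at integer points, while a refutation must dispose of all the \emph{fractional} points of a polytope, where a small leading term need not dominate. We show that a few cuts restore the order of the scales.

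Finally, we show that the dependence on $R$ cannot be replaced by a dependence on $\log R$. For general integer programs, branching is exponentially stronger than cutting.

\begin{theorem}\label{thm:sep}
For every $k\ge1$ there is a polytope $P_k\subseteq\RR^{2k}$, given by $O(k)$ inequalities with $O(k)$-bit integer coefficients, that has an {\SP} refutation of size $2k+1$ and satisfies $\cp(P_k)\ge 2^k-1$.
\end{theorem}

We do not decide whether the simulation over $[0,1]^n$ can be made polynomial. This is open even for small coefficients.

\subsection*{Related work}

Our proofs reuse several known tools. We express the scales of a linear form through the Diophantine decomposition of Frank and Tardos~\cite{FT}, which Dadush and Tiwari~\cite{DT} used to shorten the coefficients of {\SP} refutations. (See~\cite{FPS} for a recent use in fine-grained complexity.) Processing an inequality one bit at a time is the technique by which Bockmayr, Eisenbrand, Hartmann and Schulz~\cite{BEHS,ES} bounded the Chv\'atal \emph{rank} of polytopes in the cube. We use it to bound length, in terms of a given refutation. The recursion on the smaller subtree is that of~\cite{FGI}.

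Split cuts were introduced in~\cite{CKS}. Dash~\cite{Dash} proved lower bounds for them by extending Pudl\'ak's interpolation theorem~\cite{Pud}. Basu et al.~\cite{BCDJ} compare branching and cutting as ways of deriving inequalities. A classical example of Chv\'atal is a triangle of height $R$ in the plane in which a valid inequality needs $\Omega(R)$ cuts. This does not separate the two systems as \emph{refutation} systems, because in any fixed dimension $\cp(P)$ is bounded by a constant~\cite{CCT}. Our $P_k$ couples $k$ such triangles. Its analysis uses midpoints of $0/1$ vectors, in the spirit of~\cite{CCH,DDM}.

\section{Preliminaries}

Polytopes are bounded and may be empty. A \emph{cut} for $P$ is an inequality $c\cdot x\ge\beta$, with $c\in\Z^n$ and $\beta\in\Z$, such that $c\cdot x>\beta-1$ for all $x\in P$. Changing signs, $c\cdot x\le\beta$ is a cut if $c\cdot x<\beta+1$ on $P$. A \emph{derivation} from $P$ of length $\ell$ is a sequence of $\ell$ inequalities, each a cut for the intersection of $P$ with the earlier ones. It \emph{derives} any inequality that holds on the final polytope. It is a \emph{refutation} if the final polytope is empty. Thus $\cp(\emptyset)=0$.

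This is the usual system up to polynomial factors. Suppose $P$ is given by integer inequalities. By the theorems of Farkas and Carath\'eodory, each cut follows by rounding a nonnegative combination of $O(n)$ earlier inequalities. Moreover, a refutation can be rewritten so that its total number of bits is polynomial in its length and in the size of the input~\cite{CCT,BC}.

An {\SP} refutation of $P$ is a binary tree. At each internal node, the two outgoing edges are labelled $a\cdot x\le b-1$ and $a\cdot x\ge b$, for some $a\in\Z^n$ and $b\in\Z$. At each leaf, no point of $P$ satisfies all the inequalities on the path from the root. Its \emph{size} is the number of leaves.

The following is immediate from the definitions, and we use it freely.

\begin{prop}\label{prop:mono}
If $Q\subseteq P$, then every derivation from $P$ is a derivation from $Q$, and every {\SP} refutation of $P$ is one of $Q$. In particular, $\cp(Q)\le\cp(P)$.
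\end{prop}

We also need the fact that a refutation of a face lifts to the whole polytope. It goes back to Schrijver~\cite{Sch} and is central to~\cite{CCT,DT,FGI}. A proof is included in Appendix~\ref{app:lift}.

\begin{prop}[Lifting]\label{prop:lift}
Let $c\in\Z^n$ and $\gamma\in\Z$, and suppose that $c\cdot x\ge\gamma$ on the polytope $P$. If $\cp(P\cap\{c\cdot x=\gamma\})\le L$, then $c\cdot x\ge\gamma+1$ has a derivation from $P$ of length at most $L+1$.
\end{prop}

\section{Cutting Planes versus Stabbing Planes}

We prove Theorem~\ref{thm:deduction} in two steps. We first replace an arbitrary inequality by a \emph{normal form}, consisting of at most $n+1$ inequalities with polynomially many bits. We then derive each of these through a sequence of increasingly accurate approximations.

The normal form is built from the following description of the scales of a vector.

\begin{prop}[\cite{FT}]\label{prop:scales}
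Let $\alpha\in\RR^m$ be nonzero and let $N\ge2$ be an integer. There are $k\le m$, nonzero vectors $p_1,\dots,p_k\in\Z^m$ with $\nrm{p_j}\le N^m$, and reals $\lambda_1,\dots,\lambda_k>0$ such that $\alpha=\sum_j\lambda_jp_j$ and the tails $r_j=\sum_{i>j}\lambda_ip_i$ satisfy
\[
\nrm{r_j}\le\lambda_j/N \qquad\text{and}\qquad \nrm{r_{j-1}}=\lambda_j\nrm{p_j}\qquad (1\le j\le k).
\]
\end{prop}

\begin{proof}
Put $r_0=\alpha$. Given $r_{j-1}\neq0$, let $u=r_{j-1}/\nrm{r_{j-1}}$. By Dirichlet's theorem on simultaneous approximation, there are an integer $1\le t\le N^m$ and a vector $p_j\in\Z^m$ with $\nrm{tu-p_j}<1/N$. The vectors $p_j$ and $tu$ agree in every coordinate where $u$ is $0$ or $\pm1$, and $\nrm{p_j}=t$. Put $\lambda_j=\nrm{r_{j-1}}/t$ and
\[
r_j=r_{j-1}-\lambda_jp_j=\lambda_j(tu-p_j).
\]
Both of the required relations hold. The support of $r_j$ is strictly contained in that of $r_{j-1}$, so $r_k=0$ for some $k\le m$.
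\end{proof}

\begin{remark}
The vectors $p_j$ play the role of the lightest basis of~\cite{BD}. If $z$ is an integer vector with $\|z\|_1<N$, then $\alpha\cdot z$ has the sign of the first nonzero number among $p_1\cdot z,\dots,p_k\cdot z$. This fails for fractional $z$, since $p_1\cdot z$ may be nonzero and tiny. Part (3) of the next proposition repairs this.
\end{remark}

From now on, put $m=n+1$ and $N=nR+2$. For $x\in[0,R]^n$ write $z=(x,1)$, so that $\|z\|_1<N$.

\begin{prop}[Normal form]\label{prop:normal}
Let $a\in\Z^n$ and $b\in\Z$ be not both zero. There are $k\le m$ and $q_1,\dots,q_k\in\Z^m$ with the following properties.
\begin{enumerate}
\item $\nrm{q_j}\le N^{m(m+2)}$ for all $j$.
\item If $q_j\cdot z\ge0$ for all $j$, then $a\cdot x\ge b$.
\item Let $Q\subseteq[0,R]^n$ be a polytope on which $q_i\cdot z\ge0$ for all $i<j$ and $q_j\cdot z\le-1$. Then $a\cdot x\le b-1$ has a derivation from $Q$ of length $j$.
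\end{enumerate}
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:scales} to $\alpha=(a,-b)$, for which $\alpha\cdot z=a\cdot x-b$. For $j<k$ let $M_j=N\nrm{p_{j+1}}$. Since $\lambda_{j+1}\nrm{p_{j+1}}=\nrm{r_j}\le\lambda_j/N$, we have
\begin{equation}\label{eq:gap}
M_j\lambda_{j+1}\le\lambda_j .
\end{equation}
Define
\[
q_1=p_1,\qquad q_{j+1}=M_jq_j+p_{j+1}.
\]
In other words, we keep the order of the scales but shrink the gaps between them. As $M_j\le N^{m+1}$, induction gives $\nrm{q_j}\le N^{j(m+2)}$. This proves (1).

Substituting $p_{j+1}=q_{j+1}-M_jq_j$ into $\alpha=\sum_j\lambda_jp_j$ gives
\[
\alpha=\sum_{j<k}(\lambda_j-M_j\lambda_{j+1})\,q_j+\lambda_kq_k .
\]
By \eqref{eq:gap} this is a nonnegative combination, which proves (2).

For (3), note that $|p_{i+1}\cdot z|\le\nrm{p_{i+1}}\|z\|_1<M_i$ on $[0,R]^n$. So on any polytope in this box that satisfies $q_{i+1}\cdot z\le0$, we have
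\[
M_i\,(q_i\cdot z)\le-p_{i+1}\cdot z<M_i,
\]
that is, $q_i\cdot z<1$. Hence $q_i\cdot z\le0$ is a cut for that polytope. Starting from $Q$, we add these cuts for $i=j-1,j-2,\dots,1$ in turn. On the resulting polytope, $q_i\cdot z=0$ for all $i<j$. It follows that $p_i\cdot z=0$ for all $i<j$, and that $p_j\cdot z=q_j\cdot z\le-1$. Therefore
\[
a\cdot x-b=\lambda_j\,p_j\cdot z+r_j\cdot z\le-\lambda_j+\frac{\lambda_j}{N}\|z\|_1<0 .
\]
So $a\cdot x\le b-1$ is a cut, and it is the $j$-th one we have used.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:deduction} via Successive Approximations}

The vectors $q_j$ are still exponentially large, so we cannot remove the region $q_j\cdot z\le-1$ one hyperplane at a time. But a point far from the boundary of this region can be recognized from the leading bits of $q_j$ alone. We therefore remove such points using a truncation of $q_j$, for which the hyperplanes are far apart. Each additional bit then leaves only $nR$ hyperplanes to deal with.

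\begin{prop}\label{prop:bits}
Let $P\subseteq[0,R]^n$ be a polytope and $B\ge0$ an integer. Let $c\in\Z^n$ have all its entries in $[-2^B,2^B)$, and let $\beta\in\Z$. If $\cp(P\cap\{c\cdot x\le\beta-1\})\le L$, then $c\cdot x\ge\beta$ has a derivation from $P$ of length at most $(B+1)(nR+1)(L+1)$.
\end{prop}

\begin{proof}
Suppose that a polytope $P'\subseteq P$ satisfies $c\cdot x\ge\gamma$ for some integer $\gamma\le\beta-1$. Its face $P'\cap\{c\cdot x=\gamma\}$ lies in $P\cap\{c\cdot x\le\beta-1\}$, and so has a refutation of length at most $L$. By Proposition~\ref{prop:lift}, we can derive $c\cdot x\ge\gamma+1$ from $P'$ with at most $L+1$ cuts. Call this a \emph{step}.

We use induction on $B$. If $B=0$, then $-nR\le c\cdot x\le0$ on $P$. At most $nR+1$ steps derive $c\cdot x\ge\min(\beta,1)$. If $\beta\ge1$, the resulting polytope is empty. In either case we have derived $c\cdot x\ge\beta$.

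If $B\ge1$, write $c=2c'+e$ with $c'\in\Z^n$ and $e\in\{0,1\}^n$. The entries of $c'$ lie in $[-2^{B-1},2^{B-1})$, and $0\le e\cdot x\le nR$ on $P$. Let $\beta'$ be the integer with
\[
\beta-nR\le2\beta'\le\beta-nR+1 .
\]
If $x\in P$ and $c'\cdot x\le\beta'-1$, then $c\cdot x\le2\beta'-2+nR\le\beta-1$. Hence $\cp(P\cap\{c'\cdot x\le\beta'-1\})\le L$. By induction, we can derive $c'\cdot x\ge\beta'$ with at most $B(nR+1)(L+1)$ cuts. On the resulting polytope, $c\cdot x\ge2\beta'\ge\beta-nR$. At most $nR$ further steps derive $c\cdot x\ge\beta$.
\end{proof}

We are now ready to prove the deduction theorem.

\begin{proof}[Proof of Theorem~\ref{thm:deduction}]
If $a=0$ and $b=0$, there is nothing to derive. Otherwise take $q_1,\dots,q_k$ from Proposition~\ref{prop:normal}, and put $B=\lceil m(m+2)\log_2N\rceil+1$. We derive the inequalities $q_j\cdot z\ge0$ for $j=1,\dots,k$ in order.

Let $P'\subseteq P$ be the polytope obtained after the first $j-1$ of them have been derived, and let $Q=P'\cap\{q_j\cdot z\le-1\}$. By Proposition~\ref{prop:normal}(3), there are $j\le m$ cuts that take $Q$ to a subset of $P\cap\{a\cdot x\le b-1\}$. Thus $\cp(Q)\le L+m$. By Proposition~\ref{prop:normal}(1), we may apply Proposition~\ref{prop:bits} to $P'$, with $c$ the first $n$ coordinates of $q_j$ and $-\beta$ the last coordinate. This derives $q_j\cdot z\ge0$ with at most $(B+1)(nR+1)(L+m+1)$ cuts.

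By Proposition~\ref{prop:normal}(2), the final polytope satisfies $a\cdot x\ge b$. Since $k\le m$ and $L+m+1\le(m+1)(L+1)$, the total length is at most $K(L+1)$, where
\[
K=m(m+1)(B+1)(nR+1)=O(n^5R\log(2nR)). \qedhere
\]
\end{proof}

An inequality $c\cdot x\ge\beta$ is a \emph{split cut} for $P$ if, for some $\pi\in\Z^n$ and $\pi_0\in\Z$, it holds on both $P\cap\{\pi\cdot x\le\pi_0-1\}$ and $P\cap\{\pi\cdot x\ge\pi_0\}$. We consider rational inequalities, and scale them so that $c$ and $\beta$ are integral. Gomory mixed-integer cuts and lift-and-project cuts are split cuts. So is the saturation of a coefficient in pseudo-Boolean solving (see~\cite{GNY}).

\begin{corollary}\label{cor:split}
Any inequality that can be derived from $P\subseteq[0,R]^n$ by a sequence of $\ell$ split cuts has a {\CP} derivation of length at most $2K\ell$.
\end{corollary}

\begin{proof}
A split cut for a polytope is also one for every subset of it, so it suffices to treat $\ell=1$. On $P\cap\{c\cdot x\le\beta-1\}$ we have $\pi_0-1<\pi\cdot x<\pi_0$. The single cut $\pi\cdot x\ge\pi_0$ therefore refutes this polytope. Apply Theorem~\ref{thm:deduction} with $L=1$.
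\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} via the Deduction Theorem}

The deduction theorem makes many copies of the refutation of one side of a branch, and leaves the other side alone. Following~\cite{FGI}, we always copy the smaller side.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\theta=\log_2(K+1)$, so that $1\le\theta=O(\log(2nR))$. We show by induction on $s$ that every polytope $P\subseteq[0,R]^n$ with an {\SP} refutation of size $s$ satisfies $\cp(P)+1\le s^\theta$. If $s=1$, then $P$ is empty.

Otherwise, let the two subtrees of the root have sizes $s_1\le s_2$. Replacing $(a,b)$ by $(-a,1-b)$ interchanges the two edges. So we may assume that the first subtree refutes $P\cap\{a\cdot x\le b-1\}$ and the second refutes $P\cap\{a\cdot x\ge b\}$. By induction and Theorem~\ref{thm:deduction}, we can derive $a\cdot x\ge b$ from $P$ with at most $Ks_1^\theta$ cuts. By induction again, the resulting polytope is refuted by at most $s_2^\theta-1$ further cuts. Hence
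\[
\cp(P)+1\le Ks_1^\theta+s_2^\theta .
\]
The function $t\mapsto(s_1+t)^\theta-t^\theta$ is nondecreasing for $t\ge0$. Its value at $t=s_1$ is $(2^\theta-1)s_1^\theta=Ks_1^\theta$. Taking $t=s_2$ gives $Ks_1^\theta+s_2^\theta\le(s_1+s_2)^\theta=s^\theta$.
\end{proof}

\begin{remark}
Proposition~\ref{prop:bits} alone gives a deduction theorem whose overhead grows with the bit length of $a$. Together with the recompilation theorem of~\cite{DT}, this is another route to a quasi-polynomial simulation. The normal form is what makes the overhead in Theorem~\ref{thm:deduction} and Corollary~\ref{cor:split} independent of the inequality being derived.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:sep} via Protected Points}

Put $h=2^k$, $H=(k+1)h$ and $W=H+h$. Let $P_k$ be the set of $(x,y)\in\RR^k\times\RR^k$ such that
\[
\sum_{i=1}^k y_i\ge1
\]
and, for every $i$,
\[
0\le x_i\le1,\qquad y_i\ge-h,\qquad y_i\le2Wx_i,\qquad y_i\le2W(1-x_i).
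\]
Thus $y_i$ must be nonpositive when $x_i$ is an integer, but can be as large as $W$ when $x_i=1/2$.

We will show that $P_k$ contains a large box above the midpoint of any two $0/1$ vectors. A cut can shrink each box by one unit and destroy the boxes that belong to one of the vectors, and it can do no more than that.

For distinct $\sigma,\tau\in\{0,1\}^k$ and $0\le t\le h$, let $F_t(\sigma,\tau)$ be the set of points $(x,y)$ with $x=(\sigma+\tau)/2$ and
\[
-(h-t)\le y_i\le0\quad\text{if }\sigma_i=\tau_i,\qquad\qquad |y_i-H|\le h-t\quad\text{if }\sigma_i\ne\tau_i .
\]
These sets are nonempty, and they shrink as $t$ grows.

\begin{prop}\label{prop:protect}
Let $0\le t\le2^k-2$, and let $Q$ be obtained from $P_k$ by a derivation of length $t$. There is a set $S\subseteq\{0,1\}^k$ of size $2^k-t$ such that $F_t(\sigma,\tau)\subseteq Q$ for all distinct $\sigma,\tau\in S$.
\end{prop}

\begin{proof}
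For $t=0$, take $S=\{0,1\}^k$ and consider a point of $F_0(\sigma,\tau)$. If $\sigma_i=\tau_i$, then $x_i\in\{0,1\}$ and $-h\le y_i\le0$. Otherwise $x_i=1/2$ and $H-h\le y_i\le W$. The second case occurs at least once, so $\sum_iy_i\ge(H-h)-(k-1)h=h\ge1$. Hence the point lies in $P_k$.

Now suppose that $Q$ and $S$ are as claimed for some $t<2^k-2$. Let the next cut be $c\cdot x+e\cdot y\le\beta$, where $c,e\in\Z^k$ and $\beta\in\Z$. By the definition of a cut,
\begin{equation}\label{eq:cut}
c\cdot x+e\cdot y<\beta+1\quad\text{on }Q .
\end{equation}
Let $\sigma^*$ maximize $c\cdot\sigma$ over $\sigma\in S$, and put $S'=S\setminus\{\sigma^*\}$. Take distinct $\sigma,\tau\in S'$ and a point $(x,y)\in F_{t+1}(\sigma,\tau)$. This point lies in $Q$, and we must show that it satisfies the cut. There are two cases.

\begin{enumerate}
\item For some $i$, either $e_i<0$, or $e_i>0$ and $\sigma_i\neq\tau_i$. Adding the sign of $e_i$ to $y_i$ gives a point of $F_t(\sigma,\tau)\subseteq Q$. It also increases $c\cdot x+e\cdot y$ by $|e_i|\ge1$. By \eqref{eq:cut}, the original point satisfies $c\cdot x+e\cdot y<\beta$.

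\item All entries of $e$ are nonnegative, and $e_i=0$ whenever $\sigma_i\ne\tau_i$. Then $e\cdot y\le0$. By symmetry we may assume that $c\cdot\sigma\ge c\cdot\tau$, and so
\[
c\cdot x+e\cdot y\le c\cdot\sigma .
\]
The set $F_t(\sigma,\sigma^*)\subseteq Q$ contains a point $(x',y')$ with $y'\in\{0,H\}^k$. For this point, $e\cdot y'\ge0$ and $c\cdot x'=(c\cdot\sigma+c\cdot\sigma^*)/2\ge c\cdot\sigma$. By \eqref{eq:cut}, we get $c\cdot\sigma<\beta+1$. As $c\cdot\sigma$ is an integer, it is at most $\beta$.
\end{enumerate}
In both cases the point survives, so the claim holds for $t+1$ with the set $S'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
By Proposition~\ref{prop:protect}, no derivation of length at most $2^k-2$ is a refutation. Hence $\cp(P_k)\ge2^k-1$.

For the {\SP} refutation, take $i=1,\dots,k$ in turn and branch on $y_i\le0$ or $y_i\ge1$. On the side $y_i\ge1$, branch on $x_i\le0$ or $x_i\ge1$. Both of these children are empty. On the side $y_i\le0$, continue with the next index. The last node has $y_i\le0$ for all $i$, which contradicts $\sum_iy_i\ge1$. The tree has $2k+1$ leaves.
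\end{proof}

\begin{remark}
The polytope $P_k$ is also refuted by the $k$ split cuts $y_i\le0$. After an integer translation, it lies in $[0,R]^{2k}$ with $R=(k+3)2^k$. The proof of Corollary~\ref{cor:split} then shows that any $K$ for which Theorem~\ref{thm:deduction} holds satisfies $K(2k,R)\ge(2^k-1)/(2k)=\Omega(R/\log^2R)$. So the linear dependence on $R$ is optimal up to logarithmic factors.
\end{remark}

\section{Summary and Conclusion}

We have shown that the size of the coefficients gives branching at most a quasi-polynomial advantage over cutting, while the range of the variables can give it an exponential one. The reason for the first fact is that a single linear form has few scales, and {\CP} can work through them one at a time. The results suggest the following questions.

\begin{enumerate}
\item Does {\CP} polynomially simulate {\SP} over $[0,1]^n$? Can the construction of Theorem~\ref{thm:sep} be nested so as to give a superpolynomial separation with variables of polynomial range?
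\item What is the least possible overhead $K(n,1)$ in the deduction theorem? We have made no attempt to optimize the power of $n$.
\item The lifting in Proposition~\ref{prop:lift} produces large coefficients. Can {\CP} with polynomially bounded coefficients quasi-polynomially simulate {\SP}?
\end{enumerate}

\appendix

\section{Lifting a Refutation of a Face}\label{app:lift}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Let $F=P\cap\{c\cdot x=\gamma\}$. We use induction on $\cp(F)$. If $\cp(F)=0$, then $F$ is empty. So $c\cdot x>\gamma$ on $P$, and $c\cdot x\ge\gamma+1$ is itself a cut.

Otherwise, let $g\cdot x\ge\delta$ be the first cut of a shortest refutation of $F$. For a positive integer $T$, consider the inequality
\begin{equation}\label{eq:rot}
(g+Tc)\cdot x\ge\delta+T\gamma .
\end{equation}
Let $v$ be a vertex of $P$. If $v\in F$, then $g\cdot v>\delta-1$, and so $(g+Tc)\cdot v>\delta+T\gamma-1$ for every $T$. If $v\notin F$, then $c\cdot v>\gamma$, and the same strict inequality holds for all large $T$. There are finitely many vertices, so \eqref{eq:rot} is a cut for $P$ when $T$ is large enough.

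Let $P'$ be the polytope obtained by adding this cut. It satisfies $c\cdot x\ge\gamma$, and
\[
P'\cap\{c\cdot x=\gamma\}=F\cap\{g\cdot x\ge\delta\}
\]
has a refutation of length $\cp(F)-1$. By induction, $c\cdot x\ge\gamma+1$ has a derivation from $P'$ of length at most $\cp(F)$. Together with \eqref{eq:rot}, this gives a derivation from $P$ of length at most $\cp(F)+1\le L+1$.
\end{proof}

\end{document}
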